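\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\numberwithin{equation}{section}

\renewcommand\>{\rangle}
\newcommand\<{\langle}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\ee{\mathbf{e}}
\DeclareMathOperator\Ap{Ap}
\DeclareMathOperator\mean{mean}
\DeclareMathOperator\vol{vol}

\begin{document}

\title[Numerical semigroups, gluings, and staircases]{Numerical semigroups, gluings, and staircases:\ \\ the limiting density below the conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}


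\begin{abstract}
Wilf's conjecture predicts that a numerical semigroup with $e$ minimal generators contains at least a proportion $1/e$ of the non-negative integers below its conductor.  In 2011, Zhai asked for the lower limit $\alpha_e$ of this proportion when $e$ is fixed and the multiplicity grows, and the answer has been known only for $e \le 3$.
In this paper, we prove $\alpha_e \le 1/(e-1)$ for every $e \ge 3$, with equality whenever $e \ge 64$.  The extremal semigroups arise from a gluing construction, viewed as a translation in the Kunz cone.  We also prove that any covering of $\RR^d$ by translates of a simplex has density at least linear in $d$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A \emph{numerical semigroup} is an additive submonoid $S \subseteq \ZZ_{\ge 0}$ with finite complement.  We always assume $S \ne \ZZ_{\ge 0}$, and we write
$$S = \<m, n_1, \ldots, n_d\>, \qquad m < n_1 < \cdots < n_d,$$
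in terms of its minimal generators.  Here, $m$ is the \emph{multiplicity} of $S$ and $e = d + 1$ is its \emph{embedding dimension}.  The \emph{conductor} $c = c(S)$ is the least integer with $c + \ZZ_{\ge 0} \subseteq S$, and $\ell = \ell(S)$ denotes the number of elements of $S$ smaller than $c$.  Both $c$ and $\ell$ can be read from the \emph{Ap\'ery set}
$$\Ap(S;m) = \{w \in S : w - m \notin S\},$$
which consists of the least element of $S$ in each residue class modulo $m$.

In 1978, Wilf~\cite{wilf} asked whether $\ell/c \ge 1/e$ always holds.  Zhai~\cite{zhai} proved that it holds asymptotically for each fixed $e$, and asked in \cite[Question~1]{zhai} for the value of
$$\alpha_e = \liminf_{m \to \infty} \frac{\ell(S)}{c(S)},$$
where $S$ ranges over the numerical semigroups of embedding dimension $e$.  In other words, $\alpha_e$ is the optimal constant in Wilf's inequality for large multiplicity.  It is the least element of the set $\mathcal L_e$ of all limits of $\ell/c$ along sequences of such semigroups with $m \to \infty$.  Classically, $\alpha_2 = 1/2$.

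The strongest results so far are due to Svoray~\cite{svoray}, who recently showed that Wilf's inequality has at most finitely many exceptions.  Concerning Zhai's question, \cite[Theorem~C]{svoray} states that $\alpha_3 = \sqrt 2 - 1$ and
\begin{equation}\label{eq:svoray}
\frac{1}{e}\bigg(1 + \frac{1 - 16^{-1/d}}{15(3d^2 - 2)}\bigg) \le \alpha_e \le \frac{1}{1 + \sqrt{e-1}}
\end{equation}
for every $e \ge 3$.  The value of $\alpha_e$ is left open there for all $e \ge 4$.

The goal of this paper is to answer Zhai's question in all but finitely many embedding dimensions.  We prove that
$$\alpha_e = \frac{1}{e-1} \qquad \text{and} \qquad \mathcal L_e = \Big[\frac{1}{e-1}, \frac{1}{2}\Big] \qquad \text{for every } e \ge 64$$
(Theorem~\ref{t:main}).  For $4 \le e \le 63$, we prove only that $\alpha_e \le 1/(e-1)$.  This improves the upper bound in~\eqref{eq:svoray}, but the exact value in these cases remains open.  Our proof rests on two geometric observations.

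\begin{itemize}
\item
Ap\'ery sets are integer points of a cone that goes back to Kunz~\cite{kunz}.  Autry et al.~\cite{kunzfaces2} showed that scaling a semigroup by $\beta$ and adjoining one generator amounts to embedding one such cone in another, and then moving along a ray that is constant on the cosets of a subgroup of index $\beta$.  Moving in other directions that are constant on cosets drives $\ell/c$ down to $1/\beta$, at the cost of $\beta - 1$ new generators (Theorem~\ref{t:upper}).

\item
The factorizations of an Ap\'ery set form a staircase that tiles $\ZZ^d$.  If $\ell/c$ stays below $1/d$ by a fixed amount as $m$ grows, then this staircase has small steps and resembles a simplex along most coordinate directions.  For large $d$, such a staircase cannot tile (Theorem~\ref{t:staircase}).
\end{itemize}

Comparing staircases with simplices also yields two results that hold in every dimension.

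\begin{itemize}
\item
Every numerical semigroup satisfies $\ell/c > (\ln 2)/e$ (Proposition~\ref{p:logtwo}).  This should be compared with the uniform bound $2/(e^2 - e + 2)$ of Hellus, Rechenauer and Waldi~\cite{hrw}.

\item
Every covering of $\RR^d$ by translates of a simplex has density greater than $d/\exp(1)$ (Theorem~\ref{t:covering}), which is within a logarithmic factor of the upper bound of Rogers~\cite{rogers}.  The best earlier bound we know for general $d$ is $1 + 2^{-(3d+7)}$, proved for lattice coverings by Xue and Zong~\cite{xuezong}.
\end{itemize}

The paper is organized as follows.  Section~\ref{sec:background} collects what we need about group cones and staircases.  In Section~\ref{sec:gluing}, we describe the Ap\'ery sets of a family of gluings (Proposition~\ref{p:gluing}) and deduce the upper bound on $\alpha_e$ (Theorem~\ref{t:upper}).  Section~\ref{sec:depth} contains several estimates for a random point of a staircase, which we combine in Section~\ref{sec:limit} to obtain an explicit inequality (Corollary~\ref{c:inequality}) and the value of $\alpha_e$ (Theorem~\ref{t:main}).  The two results listed last are proved in Section~\ref{sec:uniform}.

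\section{Group cones and staircases}
\label{sec:background}

In this section, we express $\ell/c$ in terms of a function on the group cone of~\cite{kunzfaces1}, and we recall how an Ap\'ery set gives rise to a staircase.

\begin{defn}\label{d:groupcone}
Fix a finite Abelian group $G$.  The \emph{group cone} $\mathcal C(G)$ consists of the points $x \in \RR_{\ge 0}^G$ with $x_0 = 0$ and $x_g + x_h \ge x_{g+h}$ for all $g, h \in G$.  The \emph{density} of a nonzero point $x \in \mathcal C(G)$ is
$$\delta(x) = 1 - \frac{\mean(x)}{\max(x)},$$
where the mean and maximum are taken over all $|G|$ coordinates.
\end{defn}

Indexing $\Ap(S;m)$ by residue classes yields a point of $\mathcal C(\ZZ_m)$, called the \emph{Ap\'ery tuple} of $S$.  Part~(a) of the following lemma restates the formulas of Selmer~\cite{selmer}.

\begin{lemma}\label{l:selmer}
Let $x$ denote the Ap\'ery tuple of $S = \<m, n_1, \ldots, n_d\>$.
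\begin{enumerate}[(a)]
\item
We have $\max(x) = c + m - 1$ and $\max(x) - \mean(x) = \ell + \tfrac{1}{2}(m-1)$.

\item
If $d$ is fixed and $m \to \infty$, then $n_1/c \to 0$ and $\ell/c - \delta(x) \to 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The largest integer outside $S$ is $\max(x) - m$.  The residue class of $w \in \Ap(S;m)$ contains $\lfloor w/m \rfloor$ non-negative integers outside $S$, so $c - \ell = \mean(x) - \tfrac{1}{2}(m-1)$.  This proves~(a).

Each of the $m$ elements of $\Ap(S;m)$ is a sum of at most $\max(x)/n_1$ terms from $n_1, \ldots, n_d$, so $m \le (1 + \max(x)/n_1)^d$.  Hence $\max(x)/n_1 \to \infty$.  Since $m < n_1$, part~(b) now follows from part~(a).
\end{proof}

\begin{defn}\label{d:staircase}
A finite set $I \subset \ZZ_{\ge 0}^d$ is a \emph{tiling staircase} if
\begin{enumerate}[(i)]
\item
$y \in I$ whenever $z \in I$ and $0 \le y \le z$ coordinatewise; and

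\item
some homomorphism $\pi:\ZZ^d \to G$ to a finite Abelian group restricts to a bijection $I \to G$.
\end{enumerate}
Writing $\ee_1, \ldots, \ee_d$ for the standard basis, an \emph{$i$-line} of $I$ is a nonempty set of the form $I \cap (z + \ZZ\ee_i)$.
\end{defn}

The next lemma is an observation of Zhai~\cite{zhai}.  For the relationship between staircases and the faces of $\mathcal C(\ZZ_m)$, see~\cite{kunzfaces4}.

\begin{lemma}\label{l:aperystaircase}
If $S = \<m, n_1, \ldots, n_d\>$, then $z \mapsto z_1n_1 + \cdots + z_dn_d$ maps some tiling staircase $I \subset \ZZ_{\ge 0}^d$ bijectively onto $\Ap(S;m)$.
\end{lemma}

\begin{proof}
No factorization of an element of $\Ap(S;m)$ involves $m$.  Let $I$ consist of the lexicographically first factorization of each such element.  If $z \in I$ and $0 \le y \le z$, then $y$ is a factorization of an element of $\Ap(S;m)$.  It is the first one, since an earlier factorization $y'$ would make $z - y + y'$ earlier than $z$.  This verifies~(i), and~(ii) follows upon reducing modulo $m$.
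\end{proof}

\section{Gluing along a point of the group cone}
\label{sec:gluing}

A \emph{monoscopic gluing} of a numerical semigroup $S_0$, in the sense of~\cite{kunzfaces2}, has the form $\beta S_0 + \<\alpha\>$, and it is the disjoint union of the translates of $\beta S_0$ by $0, \alpha, \ldots, (\beta - 1)\alpha$.  In this section, we let these translates vary independently (Definition~\ref{d:gluing}), and we find the limiting densities that result (Theorem~\ref{t:upper}).

\begin{defn}\label{d:gluing}
Fix a numerical semigroup $S_0$ and an integer $\beta \ge 2$.  Let $b_0 = 0$, and fix positive integers $b_1, \ldots, b_{\beta-1}$ with $b_i \equiv i \bmod \beta$ such that
\begin{equation}\label{eq:gluing}
b_i + b_j - b_{i+j} \in \beta S_0 \setminus \{0\} \qquad \text{for all nonzero } i, j \in \ZZ_\beta.
\end{equation}
We call $S = \bigcup_{i \in \ZZ_\beta} (b_i + \beta S_0)$ a \emph{coset gluing} of $S_0$.
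\end{defn}

\begin{prop}\label{p:gluing}
Suppose $S$ is a coset gluing of a semigroup $S_0$ of multiplicity $N$.
\begin{enumerate}[(a)]
\item
The set $S$ is a numerical semigroup, and
$$\Ap(S;\beta N) = \{b_i + \beta w : i \in \ZZ_\beta \text{ and } w \in \Ap(S_0;N)\}.$$

\item
If $b_1, \ldots, b_{\beta-1}$ exceed the minimal generators of $\beta S_0$, then together with those generators they form the minimal generating set of $S$.
\end{enumerate}
\end{prop}

\begin{proof}
Closure under addition follows from~\eqref{eq:gluing}.  The elements of $S$ congruent to $i$ modulo $\beta$ are exactly those of $b_i + \beta S_0$, which yields the rest of~(a).  The elements listed in~(b) clearly generate $S$.  By~\eqref{eq:gluing}, a sum of two nonzero elements of $S$ that is congruent to $i$ exceeds $b_i$, so each $b_i$ with $i \ne 0$ is a minimal generator.  The minimal generators of $\beta S_0$ remain minimal since they are smaller than every nonzero $b_i$.
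\end{proof}

\begin{example}\label{e:gluing}
Taking $S_0 = \<2,3\>$, $\beta = 3$, $b_1 = 100$ and $b_2 = 101$ yields the semigroup $S = \<6, 9, 100, 101\>$, with
$$\Ap(S;6) = \{0, 9\} \cup \{100, 109\} \cup \{101, 110\}.$$
Here, $c = 105$ and $\ell = 36$.  All but two of the elements of $S$ below $c$ are multiples of~$3$, which is why $\ell/c$ is close to $1/3$.
\end{example}

\begin{remark}\label{r:betaray}
Each $x \in \mathcal C(\ZZ_\beta)$ pulls back along $\ZZ_{\beta N} \to \ZZ_\beta$ to a point $\widetilde x \in \mathcal C(\ZZ_{\beta N})$, and $\delta(\widetilde x) = \delta(x)$ when $x \ne 0$.  If $x$ is integral, then by Proposition~\ref{p:gluing}(a), replacing each $b_i$ with $b_i + \beta N x_i$ adds $\beta N \widetilde x$ to the Ap\'ery tuple.  The choice $x_i = i$ is the \emph{beta ray} of \cite[Section~6]{kunzfaces2}, which has density $1/2$.  The choice $x_1 = \cdots = x_{\beta-1} = 1$ has density $1/\beta$.  The proof below uses the directions between these two.
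\end{remark}

\begin{thm}\label{t:upper}
For every $e \ge 3$, we have $[\tfrac{1}{e-1}, \tfrac{1}{2}] \subseteq \mathcal L_e$.  In particular, $\alpha_e \le \tfrac{1}{e-1}$.
\end{thm}

\begin{proof}
Let $\beta = e - 1$, and fix integers $p \ge 1$ and $q \ge 0$.  Define $x \in \mathcal C(\ZZ_\beta)$ by $x_0 = 0$ and $x_i = p + qi$ for $1 \le i < \beta$, and note that $x_i + x_j - x_{i+j} \ge 1$ for all nonzero $i, j \in \ZZ_\beta$.  Given $N \ge 2$, let
$$S_0 = \<N, N+1\> \qquad \text{and} \qquad b_i = \beta N^3 x_i + i \quad \text{for } 0 \le i < \beta.$$
Each integer in~\eqref{eq:gluing} is a multiple of $\beta$ and is at least $\beta N^3$.  Since $c(S_0) = N(N-1)$, condition~\eqref{eq:gluing} holds.  By Proposition~\ref{p:gluing}(b), the resulting coset gluing $S$ has multiplicity $\beta N$ and embedding dimension $e$.

Every element of $\Ap(S_0;N)$ is less than $N^2$, so by Proposition~\ref{p:gluing}(a), the Ap\'ery tuple of $S$ differs from $\beta N^3 \widetilde x$ by $O(N^2)$ in each coordinate.  As $N \to \infty$, Lemma~\ref{l:selmer}(b) yields
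$$\frac{\ell(S)}{c(S)} \longrightarrow \delta(x) = \frac{p \cdot \tfrac{1}{\beta} + q(\beta - 1) \cdot \tfrac{1}{2}}{p + q(\beta - 1)}.$$
These weighted averages are dense in $[1/\beta, 1/2]$, and $\mathcal L_e$ is closed.
\end{proof}

\section{The depth of a random point in a staircase}
\label{sec:depth}

We now turn to lower bounds.  In this section, we study how far a random point of a weighted staircase lies below the maximum weight.  Lemmas~\ref{l:reflection}--\ref{l:decay} use only Definition~\ref{d:staircase}(i), and the tiling property enters in Proposition~\ref{p:packing}.  Since $n_1$ is negligible compared to $c$ by Lemma~\ref{l:selmer}(b), we can afford to make the first coordinate continuous.

\begin{notation}\label{n:random}
Throughout this section, fix a tiling staircase $I \subset \ZZ_{\ge 0}^d$ and a vector $a \in \RR_{> 0}^d$, scaled so that
\begin{equation}\label{eq:scale}
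a_1 + \max_{z \in I} (a \cdot z) = d.
\end{equation}
Choose $(z, \theta) \in I \times [0,1)$ uniformly at random, and let $t_i$ denote the largest $i$-th coordinate on the $i$-line through $z$.  Define
$$\begin{array}{l@{\qquad}l@{\qquad}l}
X_1 = a_1(z_1 + \theta), & Y_1 = a_1(t_1 + 1) - X_1, & \\[2pt]
X_i = a_iz_i, & Y_i = a_it_i - X_i & \text{for } 2 \le i \le d.
\end{array}$$
We call $X_0 = d - X_1 - \cdots - X_d$ the \emph{depth}.  The variable $Y_i$ measures how far the point can move in direction $i$, and $T_i = X_0 - Y_i$ is the depth at which it stops.  By~\eqref{eq:scale}, each $T_i \ge 0$.  Lastly, let
$$\eta = \EE X_0, \qquad D_i = \EE T_i, \qquad \text{and} \qquad D = D_2 + \cdots + D_d,$$
and write $x^+ = \max(x, 0)$.
\end{notation}

Conditioned on $z_2, \ldots, z_d$, the variable $X_1$ is uniform on an interval $[0, \lambda)$, and $X_0 + X_1$ is constant.  We refer to these conditional spaces as \emph{fibers}.

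Our first lemma is the averaging argument of Zhai~\cite{zhai} with the error terms $T_i$ retained, as they are in \cite[Lemma~2.6]{svoray}.

\begin{lemma}\label{l:reflection}
We have $\EE X_1 \le \eta$, and for any continuous function $g$,
\begin{equation}\label{eq:reflection}
d \, \EE[g(X_1) X_0] = \EE[g(X_1)(d - X_1)] + \EE[g(X_1)(T_2 + \cdots + T_d)].
\end{equation}
In particular, $d(1 - \eta) = \EE X_1 - D$.
\end{lemma}

\begin{proof}
On each fiber, $X_1$ and $Y_1$ have the same mean, so $\EE X_1 = \EE Y_1 \le \eta$.  For $i \ge 2$, reversing every $i$-line preserves the measure, fixes $X_1$, and exchanges $X_i$ with $Y_i$.  Therefore,
$$\EE[g(X_1)X_i] = \EE[g(X_1)(X_0 - T_i)].$$
Summing over $i \ge 2$ and substituting $X_2 + \cdots + X_d = d - X_0 - X_1$ yields~\eqref{eq:reflection}.  The final claim is the case $g = 1$.
\end{proof}

The next two lemmas will show that if $D < \EE X_1$, then most of the weights are small.

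\begin{lemma}\label{l:tail}
For every $s > 0$, we have $s \, \EE(X_1 - s)^+ \le \EE\min(X_1, s) + D$.
\end{lemma}

\begin{proof}
Lowering $X_1$ by $s$ raises $X_0$ by $s$, and it defines a measure preserving injection from the part of each fiber where $X_1 \ge s$ into that fiber.  As such,
$$\EE[(X_1 - s)^+(X_0 + s)] \le \EE[X_1X_0].$$
Applying~\eqref{eq:reflection} with $g(x) = x$ and with $g(x) = (x - s)^+$, and using $0 \le X_1 \le d$, we obtain
\begin{align*}
d \, \EE[X_1X_0] &\le \EE[X_1(d - X_1)] + dD, \\
d \, \EE[(X_1 - s)^+X_0] &\ge \EE[(X_1 - s)^+(d - X_1)].
\end{align*}
These three inequalities combine to give
$$ds \, \EE(X_1 - s)^+ \le \EE[\min(X_1, s)(d - X_1)] + dD \le d \, \EE\min(X_1, s) + dD,$$
as desired.
\end{proof}

\begin{lemma}\label{l:steps}
For each $i \ge 2$, we have $D_i \ge \tfrac{1}{2}\EE\min(X_1, a_i)$.
\end{lemma}

\begin{proof}
Since $T_i \ge 0$ and $X_0 - T_i$ is a multiple of $a_i$, the variable $T_i$ is at least the remainder of $X_0$ modulo $a_i$.  Fix a fiber of length $\lambda = qa_i + r$, where $q \in \ZZ_{\ge 0}$ and $0 \le r < a_i$.  On this fiber, $X_0$ runs through an interval of length $\lambda$, so the integral of its remainder is at least $\tfrac{1}{2}(qa_i^2 + r^2)$.  It remains to check that
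$$\int_0^\lambda \min(x, a_i) \, dx \le qa_i^2 + r^2.$$
If $q = 0$, the left side equals $\tfrac{1}{2}r^2$.  Otherwise, it equals $qa_i^2 + ra_i - \tfrac{1}{2}a_i^2$, and we have $ra_i - \tfrac{1}{2}a_i^2 \le \tfrac{1}{2}r^2$.
\end{proof}

Small weights, in turn, prevent the mean depth from being carried by a few very deep points.

\begin{lemma}\label{l:decay}
For any $B \subseteq \{2, \ldots, d\}$ and $t \ge 0$, we have
$$|B| \, \EE(X_0 - t)^+ \le D + \Big(d + \sum_{i \in B} a_i\Big) \PP(X_0 > t).$$
\end{lemma}

\begin{proof}
Fix $i \in B$, and suppose a given $i$-line has $r$ points with $Y_i > t$.  At these points, $X_i + a_i$ takes the values $a_i, 2a_i, \ldots, ra_i$.  The values of $Y_i - t$ there, listed in increasing order, are at most $a_i, 2a_i, \ldots, ra_i$, respectively.  Summing over all $i$-lines and using $Y_i \le X_0$, we find
$$\EE(X_0 - t)^+ - D_i \le \EE(Y_i - t)^+ \le \EE[(X_i + a_i) \mathbf 1_{X_0 > t}].$$
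Now sum over $i \in B$, and use $\sum_{i \in B} X_i \le d$.
\end{proof}

We close the section with the constraint imposed by tiling.  The idea of comparing the residues of vectors with a single negative coordinate appears, for steps of length one, in \cite[Lemma~2.7]{svoray}.  Here, we use steps of every length, and we keep only the points that can move in several directions at once.

\begin{prop}\label{p:packing}
Fix a set $A \subseteq \{2, \ldots, d\}$ of size $j \ge 1$, and let $W = \min_{i \in A} Y_i$.  For every $s \ge 0$, we have
$$(j + 1) \PP(W > s) \le 1 + j \, \PP(X_0 > 2s).$$
\end{prop}

\begin{proof}
For $i \in A$, let $h_i = \lfloor s/a_i \rfloor + 1$ and $v_i = h_i\ee_i$, and let $v_0 = 0$.  We have $W > s$ precisely when $z$ lies in
$$O = \{z \in I : z + v_i \in I \text{ for all } i \in A\}.$$
Let $\pi$ be as in Definition~\ref{d:staircase}.  We claim $\pi$ is injective on
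$$U = \{z - v_i : z \in O \text{ and } i \in A \cup \{0\}\}.$$
Indeed, suppose $\pi(z - v_i) = \pi(z' - v_{i'})$ with $z, z' \in O$.  The vectors $z + v_{i'}$ and $z' + v_i$ both lie in $I$ and have the same image under $\pi$, so they coincide, and thus $z - v_i = z' - v_{i'}$.  This proves the claim, and so $|U| \le |G| = |I|$.

For $i \in A$, let $O_i = \{z \in O : z_i < h_i\}$.  Each vector in $O_i - v_i$ is negative in coordinate $i$ and nowhere else, so these sets and $O$ are pairwise disjoint subsets of $U$.  Hence
$$(j + 1)|O| - \sum_{i \in A} |O \setminus O_i| = |O| + \sum_{i \in A} |O_i| \le |I|.$$
Lastly, if $z \in O \setminus O_i$, then $z - v_i \in I$, and at this point $X_0 \ge Y_i \ge 2h_ia_i > 2s$ for every~$\theta$.  It follows that $|O \setminus O_i| \le |I| \, \PP(X_0 > 2s)$, and dividing by $|I|$ completes the proof.
\end{proof}

\section{The limiting density in large embedding dimension}
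\label{sec:limit}

In this section, we combine the estimates of Section~\ref{sec:depth} to bound the mean weight of a tiling staircase (Theorem~\ref{t:staircase}), and we use this to answer Zhai's question for $e \ge 64$ (Theorem~\ref{t:main}).

\begin{thm}\label{t:staircase}
Fix $d \ge 63$, a tiling staircase $I \subset \ZZ_{\ge 0}^d$, and $a \in \RR_{> 0}^d$.  If $M$ and $\mu$ denote the maximum and the mean of $a \cdot z$ over $z \in I$, then
$$d(M - \mu) \ge M - \tfrac{1}{2}(d - 2)a_1.$$
\end{thm}

\begin{proof}
The claim is unchanged by scaling $a$, so we may adopt Notation~\ref{n:random}.  Then $M + a_1 = d$ and $\eta = M - \mu + \tfrac{1}{2}a_1$, so we must prove $\eta \ge 1$.  Suppose instead that $\eta < 1$.  Lemma~\ref{l:reflection} then implies
\begin{equation}\label{eq:assume}
D < \EE X_1 < 1 \qquad \text{and} \qquad \eta > 1 - \tfrac{1}{d} \ge \tfrac{62}{63}.
\end{equation}
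Let $k = d - 1 \ge 62$.

We first bound the weights.  Let $\nu = \EE\min(X_1, 3) > 0$.  By Lemma~\ref{l:tail} and~\eqref{eq:assume},
$$\EE X_1 = \nu + \EE(X_1 - 3)^+ \le \tfrac{4}{3}\nu + \tfrac{1}{3}D < \tfrac{4}{3}\nu + \tfrac{1}{3}\EE X_1,$$
so $D < \EE X_1 < 2\nu$.  On the other hand, $\min(X_1, a_i) \ge \tfrac{1}{3}\min(a_i, 3)\min(X_1, 3)$, so Lemma~\ref{l:steps} gives $D_i \ge \tfrac{1}{6}\min(a_i, 3)\nu$ for each $i \ge 2$.  Summing over $i$, we conclude
\begin{equation}\label{eq:weights}
\sum_{i = 2}^d \min(a_i, 3) < 12.
\end{equation}

Next, we bound the tail of $X_0$.  Let $B = \{i \ge 2 : a_i < 3\}$ and $q = k - |B|$.  By~\eqref{eq:weights}, we have $q \le 3$ and $\sum_{i \in B} a_i < 12 - 3q$.  Since
$$\frac{D}{k - q} < \frac{1}{59} \qquad \text{and} \qquad \frac{d + 12 - 3q}{k - q} = \frac{k + 13 - 3q}{k - q} \le \frac{k + 13}{k} \le \frac{75}{62},$$
Lemma~\ref{l:decay} shows that $\psi(t) = \EE(X_0 - t)^+$ satisfies
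$$\psi(t) \le \tfrac{1}{59} + \rho \, \PP(X_0 > t) \qquad \text{for all } t \ge 0, \text{ where } \rho = \tfrac{75}{62}.$$
The function $\psi$ is Lipschitz, with $\psi(0) = \eta$ and $\psi'(t) = -\PP(X_0 > t)$ almost everywhere.  As such, $(\psi(t) - \tfrac{1}{59})\exp(t/\rho)$ is non-increasing.  Comparing its values at $0$ and $2\rho$ yields
\begin{equation}\label{eq:spread}
\EE\min(X_0, 2\rho) = \eta - \psi(2\rho) \ge \big(1 - \exp(-2)\big)\big(\eta - \tfrac{1}{59}\big).
\end{equation}

Lastly, we apply the tiling constraint.  Let $A \subset \{2, \ldots, d\}$ index the $8$ smallest of $D_2, \ldots, D_d$, so that $\sum_{i \in A} D_i \le 8D/k < \tfrac{8}{62}$.  The variable $W = \min_{i \in A} Y_i$ satisfies $W \ge X_0 - \sum_{i \in A} T_i$, and therefore
\begin{equation}\label{eq:runs}
\EE\min(W, 2\rho) \ge \EE\min(X_0, 2\rho) - \tfrac{8}{62}.
\end{equation}
Integrating the inequality in Proposition~\ref{p:packing} over $0 \le s \le 2\rho$ gives
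\begin{equation}\label{eq:integrated}
9 \, \EE\min(W, 2\rho) \le 2\rho + 8\int_0^\infty \PP(X_0 > 2s) \, ds = 2\rho + 4\eta.
\end{equation}
Since $9(1 - \exp(-2)) > 7.78$, combining \eqref{eq:spread}, \eqref{eq:runs} and~\eqref{eq:integrated} yields
$$3.78 \, \eta < \frac{7.78}{59} + \frac{72}{62} + \frac{150}{62} < 3.713.$$
However, \eqref{eq:assume} implies $3.78 \, \eta > 3.78 \cdot \tfrac{62}{63} = 3.72$, a contradiction.
\end{proof}

\begin{cor}\label{c:inequality}
If $S = \<m, n_1, \ldots, n_d\>$ has embedding dimension $e \ge 64$, then
$$c \le (e - 1)\ell + \tfrac{1}{2}(e - 3)(m + n_1 - 1).$$
\end{cor}

\begin{proof}
Apply Theorem~\ref{t:staircase} to the staircase in Lemma~\ref{l:aperystaircase}, with $a = (n_1, \ldots, n_d)$.  By Lemma~\ref{l:selmer}(a), the conclusion reads
$$d\big(\ell + \tfrac{1}{2}(m - 1)\big) \ge c + m - 1 - \tfrac{1}{2}(d - 2)n_1,$$
which rearranges to the claimed inequality.
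\end{proof}

\begin{thm}\label{t:main}
If $e \ge 64$, then $\alpha_e = \tfrac{1}{e-1}$ and $\mathcal L_e = [\tfrac{1}{e-1}, \tfrac{1}{2}]$.
\end{thm}

\begin{proof}
Divide the inequality in Corollary~\ref{c:inequality} by $c$.  Since $m < n_1$, Lemma~\ref{l:selmer}(b) implies the last term tends to $0$ as $m \to \infty$, so $\alpha_e \ge 1/(e-1)$.  Moreover, $c - 1 - n \notin S$ whenever $n \in S$, so every numerical semigroup has $\ell \le c/2$.  This proves $\mathcal L_e \subseteq [\tfrac{1}{e-1}, \tfrac{1}{2}]$, and Theorem~\ref{t:upper} supplies the reverse containment.
\end{proof}

\begin{remark}\label{r:small}
Some hypothesis on $e$ is needed in Theorem~\ref{t:main}, since $\alpha_3 = \sqrt 2 - 1 < 1/2$ by \cite[Theorem~C]{svoray}.  We do not know whether $\alpha_e = 1/(e-1)$ for $4 \le e \le 63$.  An extension of Theorem~\ref{t:staircase} to $d = 3$ would have no room to spare.  Indeed,
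$$I = \{z \in \ZZ_{\ge 0}^3 : z_1z_2 = 0 \text{ and } z_1 + z_2 + z_3 < N\}$$
is a tiling staircase, via $z \mapsto (z_1 + z_3, z_2 + z_3) \in \ZZ_N^2$.  For $a = (1,1,1)$, it has $M = N - 1$ and $M - \mu = (N-1)(2N-1)/(6N)$, so the left side of the inequality in Theorem~\ref{t:staircase} exceeds the right side by only $1/(2N)$.
\end{remark}

\section{Bounds that hold in every dimension}
\label{sec:uniform}

We finish with two results that place no restriction on $d$.  The first bounds $\ell/c$ for all numerical semigroups at once (Proposition~\ref{p:logtwo}).  The second shows that a tiling staircase is also far from a simplex in terms of volume (Theorem~\ref{t:covering} and Corollary~\ref{c:frobenius}).

The proof of the first result begins with the same summation along lines as \cite[(2.4)]{svoray}, and then estimates each term separately.

\begin{prop}\label{p:logtwo}
Every numerical semigroup satisfies
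$$e\ell \ge \sum_{t = 0}^{m-1} \frac{c + t}{m + t} > c \ln 2.$$
\end{prop}

\begin{proof}
Let $I$ be the staircase in Lemma~\ref{l:aperystaircase}.  For $z \in I$, let $w(z)$ denote the corresponding element of $\Ap(S;m)$, and let
$$H(z) = \lceil (c - w(z))/m \rceil \qquad \text{and} \qquad t(z) = w(z) + mH(z) - c.$$
The integer $H(z) \ge 0$ counts the elements of $S$ below $c$ in the class of $w(z)$, so $\sum_z H(z) = \ell$.  Also, $t(z)$ takes each of the values $0, \ldots, m - 1$ exactly once.

If $H$ takes the successive values $H_0, \ldots, H_r$ on an $i$-line, then
$$\sum_{j = 1}^r j(H_{j-1} - H_j) = \sum_{j = 0}^r H_j - (r + 1)H_r \le \sum_{j = 0}^r H_j.$$
When $z_i > 0$, the difference $h = H(z - \ee_i) - H(z) = \lceil (n_i - t(z))/m \rceil$ is at least $1$, so $n_i \le hm + t(z) \le h(m + t(z))$.  Summing over all $i$-lines, we obtain
$$\sum_{z \in I} \frac{z_in_i}{m + t(z)} \le \ell$$
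for each $i$.  Adding these $d$ inequalities to $\sum_z H(z) = \ell$ yields
$$e\ell \ge \sum_{z \in I} \frac{w(z) + mH(z)}{m + t(z)} = \sum_{t = 0}^{m-1} \frac{c + t}{m + t},$$
and $\sum_{t = 0}^{m-1} 1/(m + t) > \int_m^{2m} dx/x = \ln 2$.
\end{proof}

Now let $\Delta = \{x \in \RR_{\ge 0}^d : x_1 + \cdots + x_d \le 1\}$, of which every $d$-simplex is an affine image.  If $\Lambda \subset \RR^d$ is locally finite and $\Lambda + \Delta = \RR^d$, then the (lower) \emph{density} of this covering is
$$\vartheta = \liminf_{r \to \infty} \frac{|\Lambda \cap [-r,r]^d|}{(2r)^d} \vol(\Delta).$$
For balls, a lower bound linear in $d$ is a classical theorem of Coxeter, Few and Rogers~\cite{cfr}.  Our argument for simplices is in the spirit of the alteration method \cite[Chapter~3]{alonspencer}.  See~\cite{fuxuezong} for earlier bounds on lattice coverings when $d = 3$ and $d = 4$.

\begin{thm}\label{t:covering}
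Every covering of $\RR^d$ by translates of $\Delta$ has density
$$\vartheta \ge d\big(1 + \tfrac{1}{d}\big)^{-d} > d/\exp(1).$$
\end{thm}

\begin{proof}
Let $s = 1/d$.  For $q \in \RR^d$, define
$$\Lambda(q) = \{\lambda \in \Lambda : q - \lambda \in (1 + s)\Delta\} \qquad \text{and} \qquad \kappa(q) = \sum_{\lambda \in \Lambda(q)} \min_i (q_i - \lambda_i).$$
We claim $\kappa(q) \ge s$ for every $q$.  If not, choose $\varepsilon > 0$ with $\kappa(q) + \varepsilon|\Lambda(q)| \le s$.  For each $\lambda \in \Lambda(q)$, choose an index $i(\lambda)$ attaining the minimum above, and let
$$p = q - \sum_{\lambda \in \Lambda(q)} \big(q_{i(\lambda)} - \lambda_{i(\lambda)} + \varepsilon\big)\ee_{i(\lambda)}.$$
Then $q - p \in s\Delta$.  Some $\lambda \in \Lambda$ satisfies $p - \lambda \in \Delta$, and this $\lambda$ lies in $\Lambda(q)$ since $q - \lambda \in s\Delta + \Delta$.  However, $p_{i(\lambda)} \le \lambda_{i(\lambda)} - \varepsilon$, which contradicts $p - \lambda \in \Delta$.  This proves the claim.

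For $0 \le t \le 1/d$, the points of $\Delta$ whose coordinates all exceed $t$ occupy a proportion $(1 - dt)^d$ of its volume.  Integrating over $t$ and rescaling, we find
$$\int_{(1+s)\Delta} \min_i x_i \, dx = \frac{(1 + s)^{d+1}}{d(d + 1)} \vol(\Delta).$$
If $q \in [-r + 2, r - 2]^d$, then $\Lambda(q) \subset [-r, r]^d$, so integrating the claim over such $q$ yields
$$s(2r - 4)^d \le |\Lambda \cap [-r,r]^d| \, \frac{(1 + s)^{d+1}}{d(d + 1)} \vol(\Delta).$$
Letting $r \to \infty$, we conclude $\vartheta \ge (d + 1)(1 + \tfrac{1}{d})^{-(d+1)} = d(1 + \tfrac{1}{d})^{-d}$.
\end{proof}

The connection between lattice coverings by simplices and the Frobenius number $c - 1$ is due to Kannan~\cite{kannan}; see also~\cite{alievgruber}.  The standard lower bound on the Frobenius number is the inequality below without the factor $d(1 + \tfrac{1}{d})^{-d}$.

\begin{cor}\label{c:frobenius}
Every numerical semigroup $S = \<m, n_1, \ldots, n_d\>$ satisfies
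$$(c - 1 + m + n_1 + \cdots + n_d)^d \ge d\big(1 + \tfrac{1}{d}\big)^{-d} \, d! \, m n_1 \cdots n_d.$$
\end{cor}

\begin{proof}
Let $K = c - 1 + m + n_1 + \cdots + n_d$, and let $I$ be as in Lemma~\ref{l:aperystaircase}.  The translates of $I + [0,1)^d$ by the lattice $\ker \pi$, which has determinant $m$, tile $\RR^d$.  By Lemma~\ref{l:selmer}(a), this tile lies in the simplex
$$\{x \in \RR_{\ge 0}^d : n_1x_1 + \cdots + n_dx_d \le K\}.$$
Rescaling the coordinates gives a lattice covering by $\Delta$ of density $K^d/(d! \, mn_1 \cdots n_d)$, and Theorem~\ref{t:covering} applies.
\end{proof}

\end{document}
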